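# Spectral edges and high-energy homogenization of three-dimensional muffin-tin crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal A=-\Delta+V$ in $L_2(\mathbb R^3)$, where $V$ is a periodic array of smooth, compactly supported radial atoms on an analytic background. We prove that every edge of every spectral gap of $\mathcal A$ is attained at finitely many quasimomenta. No symmetry of the crystal, smallness or genericity is assumed. As a consequence, at each edge the resolvent and the Schrödinger group are approximated by finitely many effective operators with constant coefficients, with operator error estimates.

## Introduction

### 0.1. Homogenization as a threshold effect

Let $\mathcal A_\varepsilon=-\Delta+\varepsilon^{-2}V(x/\varepsilon)$ with periodic $V$. Birman and Suslina [2] derived operator error estimates in homogenization from the behavior of the Bloch eigenvalues near the bottom of the spectrum. The bottom is attained at a single quasimomentum and is nondegenerate.

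### 0.2. High-energy homogenization

Edges of internal gaps in several dimensions were treated in [3, 11], under the hypothesis that the edge is attained at finitely many nondegenerate points. Dorodnyi [5] approximated $e^{-i\tau\mathcal A_\varepsilon}$ near an arbitrary point of the dispersion relation, for initial data built from the Bloch waves at that point. Finitely many such local descriptions can account for all states near an edge only if the edge is attained on a finite set.

### 0.3. The structure of spectral edges

Filonov and Kachkovskiy [6] proved this finiteness in dimension two, by a method specific to that dimension. Tao and Yang [13] proved finiteness and nondegeneracy in all dimensions for a residual set of bounded potentials. Their theorem does not decide the question for a given crystal. For discrete operators on $\mathbb Z^d$, Liu [9] showed that the set has dimension at most $d-2$. See [8] for a survey and [10] for the related irreducibility problem.

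### 0.4. Main results

We settle the finiteness question in dimension three for all potentials
$$V(x)=V_0(x)+\sum_j\sum_{g\in\Gamma}v_j(x-x_j-g),\tag{0.1}$$
where $V_0$ is analytic and the atoms $v_j\in C_0^\infty$ are radial and nonzero. The lattice, the positions, the profiles and the strengths are arbitrary, and the atoms may overlap.

*Every gap edge is attained at finitely many quasimomenta* (Theorem 7.1). Homogenization with operator error estimates follows at every edge, degenerate or not (Theorem 7.3). Both results also hold for acoustic media with smooth radial inclusions.

We do not settle the question for all potentials. Purely analytic potentials, general nonradial atoms and Coulomb singularities are not covered.

### 0.5. Method

An infinite edge set gives a complex curve of singular points of the Fermi surface. We follow it to large $\operatorname{Im}k$. There the reality of $V$ forbids it to run along the intersection of two sheets with distant momenta, and this forces it to be almost flat. We then find a third sheet which it must cross. Because an atom is not analytic, the coupling to that sheet is strong enough to contradict the maximum principle.

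Complex quasimomenta go back to Thomas [14], and averaged Hill operators at infinity to Bättig, Knörrer and Trubowitz [1]. Our use of reality is familiar from two-dimensional Fermi curves [7]. The last step is inspired by the relation between Hill gaps and analyticity [15], with truncated exponential weights as in [12].

### 0.6. Plan of the paper

Sections 1 and 2 introduce the operator and reduce the problem to Theorem 2.2. Section 3 contains local reductions. Theorem 2.2 is proved in Sections 4–6, and the main results are deduced in Section 7.

### 0.7. Notation

The product $x\cdot y$ in $\mathbb C^3$ is bilinear, $x^2=x\cdot x$, $|x|$ is the Hermitian norm, and $\hat x=x/|x|$. The Levi form is $\mathcal L\Phi(v)=\sum\partial_i\bar\partial_j\Phi\,v_i\bar v_j$. Constants in $O(\cdot)$, $\lesssim$, $\asymp$ may depend on $V$, $\Gamma$ and the energy. Standard facts on analytic sets can be found in [4].

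## 1. The operator $\mathcal A$

Let $\Gamma\subset\mathbb R^3$ be a lattice with cell $\Omega$ and dual lattice $\Lambda$. We call the points of $\Lambda$ *sites*. Put $\mathcal A=-\Delta+V$.

**Condition 1.1.** *The potential has the form (0.1). The function $V_0$ is real, analytic and $\Gamma$-periodic. The points $x_j$ form a nonempty finite set and are distinct modulo $\Gamma$. Each $v_j\in C_0^\infty(\mathbb R^3)$ is real, radial and nonzero.*

Subtracting a constant, we assume that $V$ has mean zero. Its Fourier coefficients are
$$w_c=\sum_j\alpha_j(|c|)e^{-ic\cdot x_j}+O(e^{-\sigma|c|}),\qquad \alpha_j(r)=|\Omega|^{-1}\int v_j(y)e^{-iry_3}\,dy,\tag{1.1}$$
for some $\sigma>0$.

**Lemma 1.2.** *There are a sequence $\rho\to\infty$ and weights $m(r)=(1+|r|)^4e^{\nu\min(|r|,\rho_0)}$, with $\nu\to0$ and $\rho_0\le\rho$, such that, uniformly along the sequence,*
$$|\alpha_j(r)|\lesssim \frac1{m(r)},\qquad |\alpha_j'(r)|\lesssim\frac{\rho^{o(1)}}{m(r)},\qquad \max_j|\alpha_j(\rho)|\gtrsim\frac1{m(\rho)}.$$

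*Proof.* Fix $\nu>0$ and let $N(\rho_0)=\max_{j,r}m(r)|\alpha_j(r)|$. This function is continuous. It is unbounded, since the Fourier transform of a nonzero compactly supported function cannot decay exponentially.

Take the least $\rho_0$ with $N(\rho_0)=2N(0)$, and let the maximum be attained at $\rho\ge0$. Then $\rho\ge\rho_0\ge\nu^{-1}\ln2$. This gives the first and third bounds.

Each $\alpha_j$ is entire of exponential type. The Poisson inequality for $\ln|\alpha_j|$ gives $|\alpha_j(r+iy)|\lesssim\rho_0^{O(\nu)}/m(r)$ for $|y|\le1$. Cauchy's estimate gives the second bound. ∎

Uniformly in these weights,
$$|w_c|\lesssim\frac1{m(|c|)},\qquad\sum_{a\in\Lambda}\frac1{m(|c-a|)\,m(|a|)}\lesssim\frac1{m(|c|)}.\tag{1.2}$$

## 2. Spectral decomposition and the singular set

The operator $\mathcal A$ is the direct integral of $\mathcal A(k)=(-i\nabla+k)^2+V$. Fix $\lambda\in\mathbb R$. For $k=p+iq\in\mathbb C^3$, the operator $H(k)=\mathcal A(k)-\lambda$ has the matrix
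$$H_{ab}=h_a\delta_{ab}+w_{a-b},\qquad h_a=(k+a)^2-\lambda,$$
in $\ell_2(\Lambda)$. We write $W=(w_{a-b})$ and call $|q|$ the *height* of $k$.

Locally, $H(k)$ reduces to a finite holomorphic Schur complement $M(k)$. Its determinant is independent of the reduction, up to a nonvanishing factor. Define the periodic analytic sets
$$S=\{\operatorname{ord}\det M\ge2\},\qquad S'=\{\dim\operatorname{Ker}H\ge2\},\qquad S''=\{\operatorname{ord}\det M\ge3\},$$
and $Z=\overline{S\setminus S'}\cup S''\subset S$.

If $k\in S$ and $e',e''\in\mathbb C^3$, there are nonzero $u\in\operatorname{Ker}H$ and $u'\in\operatorname{Ker}H^{\mathrm t}$ with
$$\sum_au_au_a'\,(k+a)\cdot e'=\sum_au_au'_a\,(k+a)\cdot e''=0.\tag{2.1}$$
For a one-dimensional kernel this follows from $\nabla\det M=0$. Otherwise, use that two bilinear forms have a common zero on $\mathbb P^1\times\mathbb P^1$.

**Lemma 2.1.** *If $\lambda$ is a gap edge, $k$ is real and $\lambda\in\operatorname{spec}\mathcal A(k)$, then $k\in Z$.*

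*Proof.* Let $P$ be the eigenprojection, of rank $n$. Along each real line through $k$, the eigenvalues issuing from $\lambda$ are analytic and do not enter the gap. Their derivatives therefore vanish, so $P\,\nabla H\,P=0$. The Schur complement on $\operatorname{Ran}P$ thus vanishes to second order. Hence $k\in S\setminus S'$ if $n=1$, and $k\in S''$ if $n\ge2$. ∎

**Theorem 2.2.** *Under Condition 1.1, the set $Z$ is discrete for every real $\lambda$.*

Until the end of Section 6, suppose that the set $Y$ of nonisolated points of $Z$ is nonempty. It is closed and periodic, and through each of its points passes a nonconstant holomorphic disc in $Y$. Averaging Taylor's formula over small circles in this disc gives the following principle:
$$\Phi|_Y\text{ has a local maximum at }k\ \Longrightarrow\ \mathcal L\Phi(v)\le0\text{ at }k\text{ for some unit }v.\tag{2.2}$$
Taking $\Phi=|q|^2$ shows that $Y/\Lambda$ has no compact component. So $Y$ has points of every large height.

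## 3. Local reductions

### 3.1. Resonances

Let $T\to\infty$, $\ell=T^\delta$ and $L=\ell^{1000}$. The notation $L^{\pm O(1)}$ involves absolute exponents only. We fix $\delta>0$ so small that these factors are negligible against all explicit powers of $T$ below. All heights considered lie between $L/4$ and $2T$.

The real solutions of $(k+y)^2=0$ form a circle of radius $|q|$, centered at $-p$ and perpendicular to $q$. A site at distance $d$ from it has $|(k+a)^2|\asymp d(|q|+d)$. Thus a ball of radius $r\ge1$ contains $O(r)$ sites with $|h_a|\lesssim|q|$. Also,
$$2q\cdot(a-b)=\operatorname{Im}(h_a-h_b).\tag{3.1}$$

We use three terms.

- A site is *resonant* if $|h_a|\le\ell$.
- A resonant site is *isolated* if no other resonant site lies within distance $\ell$ of it.
- A *pair* consists of two sites at distance at most $L$, both with $|h|\le L$.

Let $X\in\{\ell,L\}$ satisfy $X^2\le|q|$, and let $k$ vary in a ball of bounded radius. Then
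$$\#\{a:\ |h_a|,|h_{a+c}|\le X\text{ for some such }k\text{ and some }0<|c|\le X\}\lesssim X^4.\tag{3.2}$$
Indeed, for each $c$ we have $|\hat c\cdot(k+a)|\lesssim X$, which confines $a$ to the vicinity of two arcs of length $O(X)$.

### 3.2. Isolated sites

Let $a$ be isolated. Let $\phi^a$ be supported in the ball of radius $\ell$ about $a$, equal to $1$ at $a$, and such that $H\phi^a=0$ at the other sites of that ball. Put $f_a=(H\phi^a)_a$.

The Neumann series gives $|\phi^a_{a+c}|\lesssim_N|c|^{-N}/|h_{a+c}|$ for every $N$. Hence $f_a$ is holomorphic within distance $T^{-3/2}$ of $k$, and
$$f_a=h_a+O(\ell^{-1}),\qquad H\phi^a=f_a\delta_a+O(T^{-\infty}).\tag{3.3}$$
Let $H_B$ denote $H$ with the rows and columns in $B$ deleted.

**Lemma 3.1.** *Fix $N$.*

*(a) Suppose that $B$ consists of isolated sites and $\|H_B^{-1}\|\le T^N$. Then, within $T^{-N-2}$ of $k$, the Schur complement on $B$ is $\operatorname{diag}(f_a)+O(T^{-\infty})$. If $\#B\le1$, then $k\notin S$.*

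*(b) Suppose that every resonant site outside $B$ is isolated, is farther than $\ell$ from $B$, and has $|f_a|\ge T^{-N}$. Then $\|H_B^{-1}\|\lesssim T^N$.*

*Proof.* The bound on $H_B^{-1}$ persists, up to a factor $2$, in the stated neighborhood. Now (a) follows from (3.3), Cauchy's estimate and (3.4) below. For (b), apply the same reduction to $H_B$ and all its resonant sites. ∎

Let $\tilde\phi^a$ be defined in the same way for $H^{\mathrm t}$. Then $\nabla f_a=2\sum_b\phi^a_b\tilde\phi^a_b(k+b)$. Since $2(k+a)\cdot c=h_{a+c}-h_a-|c|^2$, we obtain, with a scalar factor,
$$\nabla f_a=(2+o(1))\kappa_a,\qquad\kappa_a=k+a+O(\ell^{-2}),\qquad\kappa_a^2=O(\ell).\tag{3.4}$$

For three isolated sites at mutual distances $d_{ij}$, this gives $\kappa_i\cdot\kappa_j=-\frac12d_{ij}^2(1+o(1))$. Expanding the Gram determinant yields
$$\det(\kappa_1,\kappa_2,\kappa_3)=\pm\tfrac i2\,d_{12}d_{13}d_{23}\,(1+o(1)).\tag{3.5}$$
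The same computation applies to an arbitrary third site with $\kappa_3=k+a_3$, provided $\ell+|h_{a_3}|=o(\min(d_{13},d_{23})^2)$.

### 3.3. Sites on a line

Let $\gamma\in\Lambda$ be primitive, with $|\gamma|\le L$. Write $x=x_\perp+x_3\hat\gamma$, $s_a=k_3+a_3$ and $E=\lambda-k_\perp^2$. Then
$$h_a=2k\cdot a_\perp+|a_\perp|^2+s_a^2-E.\tag{3.6}$$
The cosets of $\mathbb Z\gamma$ are called *lines*, and $\mathbb Z\gamma$ is the *axis*.

The block of $H$ on the axis is $\mathsf h(k_3)-E$. Here $\mathsf h$ is the fiber of Hill's operator with the real potential $\sum_jw_{j\gamma}e^{ij|\gamma|s}$. If a pair on the axis contains $0$, then $|k_3|\lesssim L$ and $|E|\lesssim L^2$.

Suppose that $|q|\asymp T$ and $|k_3|,|E|\le L^3$. Using $\operatorname{Im}h_a$ for $|a|\le T^{2/3}$ and $\operatorname{Re}h_a$ otherwise, we find
$$|a_\perp|\le T^{1/100},\quad|q\cdot a_\perp|\ge T^{0.9}\quad\Longrightarrow\quad|h_a|\ge T^{0.9}.\tag{3.7}$$

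**Lemma 3.2.** *Let $k\in S$, $|q|\asymp T$ and $|k_3|,|E|\le L^3$. Suppose that $|q\cdot a_\perp|\ge T^{0.9}$ for $0<|a_\perp|\le L$, and that $\|H_{\mathbb Z\gamma}^{-1}\|\le T^{20}$. Then $|k_3-k_3^0|\le T^{-7/4}$ for some $k_3^0\in\frac12|\gamma|\mathbb Z$. Moreover, $\mathsf h(k_3^0)$ has two eigenvalues within $T^{-7/4}$ of $E$, and all others are at distance $\gtrsim1$.*

*Proof.* Take $u,u'$ as in (2.1) with $e'=\hat\gamma$ and $e''=\hat q$. Their restrictions $u^0,u'^0$ to the axis are nonzero, and we normalize them in $\ell_2$. Let $\eta$ denote quantities of size $L^{O(1)}T^{-1.8}$.

On $\mathcal N=\{0<|a_\perp|\le L\}$, solve the equation with source $-Wu^0$ by a Neumann series, using (3.7). The series converges with polynomial weights, so the residual outside $\mathcal N$ is $O(T^{-\infty})$. By the bound on $H_{\mathbb Z\gamma}^{-1}$, this solution agrees with $u$ off the axis up to $O(T^{-\infty})$, also with the weight $|a|^2$.

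The equation on the axis gives $\||a|^2u^0\|\le L^{O(1)}$. Consequently, in $\ell_2(\mathcal N)$,
$$u_a=-\frac{(Wu^0)_a}{2k\cdot a_\perp}+O(\eta).$$
For $b,b'$ on the axis, the sum $\sum_{a\in\mathcal N}w_{b-a}w_{a-b'}/(k\cdot a_\perp)$ vanishes, by the substitution $a\mapsto b+b'-a$. The same reasoning applies to $u'$. Therefore
$$(\mathsf h-E)u^0=O(\eta),\quad(\mathsf h^{\mathrm t}-E)u'^0=O(\eta),\quad\sum u^0_au'^0_as_a=O(\eta),\quad\sum u^0_au'^0_a=o(1).$$

If $|\operatorname{Im}k_3|$ exceeded a large constant, both vectors would concentrate on one site, contrary to the last relation. Hence $\operatorname{Im}k_3$ and $\operatorname{Im}\sqrt E$ are bounded. Hill's transfer matrices over a period then have norm $L^{O(1)}$.

The functions $\sum u^0_ae^{is_as}$ and $\sum u'^0_ae^{-is_as}$ solve Hill's equation up to $O(\eta)$. They have multipliers $e^{\pm2\pi ik_3/|\gamma|}$, and their Wronskian is $O(\eta)$. Their Cauchy data are thus almost parallel approximate eigenvectors of the monodromy matrix. So the two multipliers differ by $O(\eta)$, which proves the first claim.

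Now $u^0$ and $\overline{u'^0}$ are almost orthogonal quasimodes of the selfadjoint operator $\mathsf h(k_3^0)$. This gives two eigenvalues. Periodic and antiperiodic eigenvalues have multiplicity at most two and lie within $O(1)$ of the free ones. This gives the last claim, uniformly in $\gamma$. ∎

## 4. Two distant resonances

Let $k^\circ\in Y$ have height $\asymp T$. Suppose that, after a translation by $\Lambda$:

1. there is no pair at $k^\circ$;
2. two sites $0,b$ are resonant, and $\|H_{\{0,b\}}^{-1}\|\le T^{20}$;
3. for all $n=a\times a'$ with $a,a'\in\Lambda$,
$$|\hat q\times\hat n|\ge L^{-1/4}\qquad\text{whenever }0<|n|\le L^{1/30}.\tag{4.1}$$

Since $k^\circ\in S$, Lemma 3.1(a) gives $f_0,f_b=O(T^{-\infty})$ at $k^\circ$.

### 4.1. The curve $f_0=f_b=0$

Let $D=|b|>L$. Choose coordinates with $b=(0,0,D)$ and put $z=k_1+ik_2$. Orient them so that $|z|\ge|k_1-ik_2|$ at $k^\circ$, and let $z^\circ$ be the value of $z$ there.

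The curve $h_0=h_b=0$ is given by
$$k_3=-D/2,\qquad k_1-ik_2=-r_0^2/z,\qquad r_0=(D^2/4-\lambda)^{1/2}.$$
We call the circle $|z|=r_0$ its *waist*. For $|z|\ge r_0/2$ the height is $\asymp|z|$, and $\hat q$ depends only on $\arg z$. In the coordinates $(z,h_0,h_b)$, a unit change of $h_0$ or $h_b$ moves $k$ by $O(1/D)$.

Put $z=r_0e^\zeta$. On this curve, for $0<|c|\le\ell$, the functions $h_c$ and $h_{b+c}$ equal
$$|c|^2\mp Dc_3+2r_0|c_\perp|\sinh(\zeta-i\varphi_c).$$
Where such a function has modulus at most $\ell^{10}$, its derivative has modulus $\asymp D|c|$. So the set where its modulus is at most $2\ell^3$ lies, modulo $2\pi i$, in two discs of radius $O(\ell^3/D)$.

Enlarge all these discs by $\ell/D$ and merge them into disjoint discs of total radius $O(\ell^6/D)$. By assumption 1, the starting point lies outside them. Let $\Pi$ be the radial path from $z^\circ$ to the waist, with detours around these discs.

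In the $10$-neighborhood of $\Pi$, and for $|h_0|,|h_b|\le1$, we have
$$|h_c|,\ |h_{b+c}|\ge\ell^3\qquad(0<|c|\le\ell),\tag{4.2}$$
and $\hat q$ varies by $O(\ell^6/L)$. By (3.3), the equations $f_0=f_b=0$ define there a holomorphic graph $k(z)$.

Its tangent is proportional to $\kappa_0\times\kappa_b=k\times b+O(|q|)$. Thus, whenever (3.5) applies,
$$2\kappa_a\cdot k'(z)=\pm\frac{|a|\,|a-b|}{z}\,(1+o(1)).\tag{4.3}$$

Call $z$ *good* if $\|H_{\{0,b\}}(k(z))^{-1}\|<T^{100}$. Near a good point, the Schur complement is $M=\operatorname{diag}(f_0,f_b)+O(T^{-\infty})$. In a polydisc of radius $T^{-110}$ in the coordinates $(z,f_0,f_b)$, the equations
$$\partial_{f_0}\det M=\partial_{f_b}\det M=0\tag{4.4}$$
define a graph $\Sigma$. It contains all points of $S$ in the polydisc and is $O(T^{-\infty})$-close to the curve. Since $Y$ has no isolated points, $Y$ either misses the polydisc or coincides there with $\Sigma$. *Therefore $Y$ follows $k(z)$ along every good path from $z^\circ$.*

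### 4.2. The bad set

Consider a disc of radius $5$ centered on $\Pi$, with heights $\asymp t$. By Lemma 3.1(b), its bad points are of two kinds.

*First kind: a third isolated site has $|f_a|\le T^{-90}$.* By (4.3), $|f_a'|\gtrsim T^{-1}$ at such a point, while $|f_a''|\le T^5$ nearby. Subdividing into squares of side $T^{-20}$, we cover these points by discs of total radius at most $T^{-40}$.

*Second kind: sites $a$ and $a+c$ are resonant, with $0<|c|\le\ell$.* They are not collinear with $0$. Indeed, $h$ is a monic quadratic along a line, so collinearity would give $|h_c|\lesssim\ell^2$, contrary to (4.2). The three sites lie within $O(\ell/t)$ of a circle of radius $\asymp t$. Together with (3.1), this gives, for $n=c\times a$,
$$0<|n|\lesssim\ell|a|^2/t,\qquad|q\times\hat n|\lesssim\ell|a|.\tag{4.5}$$

If $|a|^2\le\ell^{25}t$, this contradicts (4.1), because $t\gtrsim L=\ell^{1000}$. The same holds for $a-b$. Thus (4.3) applies with $\kappa_a=k+a$ on the whole disc. The function $h_a$ is then bi-Lipschitz there, with derivative of modulus $\asymp|a||a-b|/t\gtrsim\ell^{25}$. By (3.2), points of the second kind lie in $O(\ell^4)$ discs of radii $O(\ell/|h_a'|)$.

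So the bad discs have total radius $o(1)$.

**Proposition 4.1.** *No good path from $z^\circ$ reaches distance $3$.*

*Proof.* Place centers along $\Pi$ at consecutive distance $1$, starting at $z^\circ$. About each center choose a circle of good points with radius in $[2,3]$. Consecutive circles intersect, and the supposed path meets the first one. Hence $Y$ follows the curve along all of them.

Let $\iota k=-\bar k-b$. Since $V$ is real,
$$H(\iota k)_{aa'}=\overline{H(k)_{b-a,b-a'}},\qquad f_0\circ\iota=\overline{f_b}.$$
On the fixed set $-b/2+i\mathbb R^3$, we can solve $f_0=0$ for each value of $\arg z$ near the end of $\Pi$, again by (3.3). This gives an arc of fixed points on our curve, within $O(1/D)$ of the waist. The last circle meets it, at a point $k_*$.

Near $k_*$, replace $z$ by $\zeta=ie\cdot(k-k_*)$, where $e$ is a real unit vector perpendicular to $b$ and $\operatorname{Im}k_*$. The graph $\Sigma$ defined by (4.4) in these coordinates is $\iota$-invariant, and its points with real $\zeta$ are fixed. At those points
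$$M=\begin{pmatrix}x&y\\ \bar y&\bar x\end{pmatrix}.$$
Since $\Sigma\subset Y$, we have $|x|=|y|$. On the other hand, (4.4) gives $|x|=o(|x|+|y|)$. So $M=0$ on a real arc of $\Sigma$, and hence on all of $\Sigma$.

Locally, then, $S\subset S'$ and $\det M$ vanishes to order exactly two. This contradicts $\Sigma\subset Z$. ∎

## 5. The set $Y$ is almost flat

### 5.1. Choice of a point

**Lemma 5.1.** *Let $k_0\in Y$ have height in $[3T/4,3T/2]$, and let $TL^{-200}\le R\le T/8$. Let $Y_0$ be the component of $Y\cap\overline B(k_0,R)$ containing $k_0$. Let $\Psi$ be smooth and plurisubharmonic, with $0\le\Psi\le1$ on $Y_0$.*

*(a) There are $k\in Y_0$ and a unit vector $v$ such that*
$$\Psi(k)\ge\Psi(k_0)-\tfrac1{10},\qquad\mathcal L\Psi(v)\lesssim R^{-2},\qquad|v\times\hat q|\gtrsim1,$$
$$1+|q\times\hat n|\gtrsim\frac{R}{|n|^6\ln T}\qquad\text{for }n=a\times a',\quad0<|n|\le\sqrt T.\tag{5.1}$$

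*(b) If (4.1) holds at this $k$, then there is a pair at $k$. With respect to its primitive direction $\gamma$,*
$$|q_3|\le T^{-7/4},\qquad|q\cdot a_\perp|\ge RL^{-7}|a_\perp|^{-5}\quad\text{for }0<|a_\perp|\le T^{1/100}.\tag{5.2}$$

*Proof.* (a) We maximize three times, in nested balls $B_j=\overline B(k_{j-1},r_j)$ with radii $R$, $100$ and $T^{-2}$. Let $\varphi$ be even with $\varphi''(s)=(1+s^2)^{-1/2}$, and put $\alpha=1/\ln T$. Define
$$U_1=\frac1{CR\ln T}\sum_{0<|c|\le T}\frac{\varphi(q\cdot c)}{|c|^5},$$
$$U_2=\frac1{CL^4}\sum_{a\in\mathcal P}(1+|h_a|^2)^\alpha,\qquad U_3=\frac1{CT}\sum_{a\in\mathcal I}(T^{-40}+|f_a|^2)^\alpha.$$
Here $\mathcal P$ consists of the sites belonging to a pair somewhere in $B_2$, and $\mathcal I$ of those isolated somewhere in $B_3$. Each $U_j$ is plurisubharmonic. For large $C$, its oscillation on $B_j$ is at most $1/20$.

Set $\Phi_0=\Psi$, and let $k_j$ maximize
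$$\Phi_j=\Phi_{j-1}+R^{-2}\bigl(r_j^2U_j-5|k-k_{j-1}|^2\bigr)$$
on $Y_0\cap B_j$. Comparison with the center shows that $|k_j-k_{j-1}|<r_j/2$ and $\Psi(k_3)\ge\Psi(k_0)-1/10$.

At the last point, which we call $k$, (2.2) gives a vector $v$ with $\mathcal L\Psi(v)\le15R^{-2}$ and $\mathcal LU_j(v)\le15r_j^{-2}$. Thus
$$|v\cdot c|^2\lesssim|c|^5(1+|q\cdot c|)R^{-1}\ln T,\qquad0<|c|\le T,\tag{5.3}$$
$$|v\cdot(k+a)|\le L^3(1+|h_a|),\qquad a\in\mathcal P,\tag{5.4}$$
$$|v\cdot\nabla f_a|\le T^3(T^{-20}+|f_a|),\qquad a\in\mathcal I.\tag{5.5}$$

Since $H(k)$ is not invertible, Lemma 3.1(b) provides either a pair or an isolated site with $|f_a|\le T^{-20}$. In both cases some site has $|h_a|\le L$ and $|v\cdot(k+a)|\le L^5$. Since $|\hat q\cdot(k+a)|\ge|q|$, it follows that $|v\times\hat q|\gtrsim1$.

The lattice $\Lambda\cap n^\perp$ has a reduced basis of length $O(|n|)$. If (5.1) failed, (5.3) for this basis would make $v$ almost parallel to $n$, and hence to $q$. This proves (a).

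(b) Suppose that there is no pair. By (5.5) and (3.5), at most two isolated sites have $|f_a|\le T^{-10}$. By Lemma 3.1 there are exactly two, so Section 4 applies with $k^\circ=k$. By (5.5), $v$ is within $T^{-5}$ of the tangent line of the curve $k(z)$.

Near $z^\circ$, bad points of the first kind are at distance at least $T^{-13}$. For those of the second kind, (4.5) and (5.1) give $|a|^2,|a-b|^2\ge T^{15/14}$. Their discs therefore have radius $O(\ell T^{-1/14})$. By (5.4), they are at distance $\gtrsim L^{-3}$ from $z^\circ$.

Seen from $z^\circ$, the bad discs subtend a total angle $o(1)$. Some segment of length $3$ is thus good, contrary to Proposition 4.1.

So there is a pair, and we translate it to contain $0$. Taking $n=\gamma\times a$ in (5.1) gives the second bound in (5.2). By (3.7) and (3.6), every resonant site off the axis has $|a_\perp|>T^{1/100}$ and $|a|^2\lesssim T|a_\perp|$.

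By (5.3) and (5.4), $|v_3|\le L^{O(1)}T^{-1/2}$ and $|v\cdot k|\le L^5$. Since $k_\perp^2=O(L^2)$, we get $v_\perp^2=o(1)$, and therefore $|v\cdot a_\perp|\ge|a_\perp|/2$. Consequently
$$|v\cdot(k+a)|\gtrsim T^{1/100}$$
for every resonant site off the axis. By (5.4) these sites are isolated, and by (5.5) they have $|f_a|\ge T^{-3}$. Lemmas 3.1(b) and 3.2 now give $|q_3|\le T^{-7/4}$. ∎

### 5.2. Flatness

Apply Lemma 5.1 at height $T$ with $R=T/8$ and $\Psi=0$. In this case (5.1) implies (4.1). We obtain a point $k^1$ and a direction $\gamma$, which we now fix. Put
$$\mathcal O_r=\{k:\ |q-q^1|\le rTL^{-100}\}.$$
By (5.1) and (5.2), condition (4.1) holds throughout $\mathcal O_4$, and so does
$$|q\cdot a_\perp|\ge TL^{-13}\qquad(0<|a_\perp|\le L).\tag{5.6}$$
In particular, every pair in $\mathcal O_4$ has direction $\gamma$.

**Lemma 5.2.** *On $Y\cap\mathcal O_3$ we have $|q_3|\le T^{-1.7}$.*

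*Proof.* Let $\theta(r)=\max_{Y\cap\mathcal O_r}|q_3|$, and suppose that $\theta(3)>T^{-1.7}$. Since $\theta(4)\le2T$, there is $r\in[3,4-1/L]$ with $\theta(r+1/L)\le2\theta(r)$.

Apply Lemma 5.1 at a point realizing $\theta(r)$, with $R=TL^{-101}$ and $\Psi=(q_3/2\theta(r))^2$. The resulting point has $\theta(r)/2\le|q_3|\le T^{-7/4}$, a contradiction. ∎

### 5.3. Decoupling of lines

Let $k\in\mathcal O_4$ and $|q_3|\le T^{-1.7}$. In the block of $H$ on a line, replace $k_3$ by $\operatorname{Re}k_3$. The result is a selfadjoint operator plus the scalar $(k_\perp+a_\perp)^2$. Let $d$ be the distance from $0$ to its spectrum, and call the line *active* if $d\le T^{-0.6}$.

On an inactive line the replacement is a relatively small perturbation, so the true block has inverse of norm $O(1/d)$. For two lines,
$$2|q\cdot(a_\perp-a'_\perp)|\le d+d'.$$
By (5.6), lines with $d\le T^{0.9}$ are more than $L$ apart.

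Delete sites from the active lines so that every remaining block has inverse of norm $O(T^{0.6})$. Let $G_0$ be the block diagonal inverse and $W'$ the coupling between lines. The separation gives $\|G_0W'G_0\|\lesssim T^{-0.3}$. Hence, for the deleted set $B$,
$$\|H_B^{-1}\|\le T^2.\tag{5.7}$$
In particular, every point of $Y\cap\mathcal O_3$ has an active line.

Call $k$ *free* if $|q\cdot a_\perp|\ge T^{-1/2}$ for $0<|a_\perp|\le10T$. At a free point at most one line is active. This remains true if $q_\perp$ moves radially by a bounded distance.

**Lemma 5.3.** *The set $Y\cap\mathcal O_1$ contains a free point. At every free point of $Y\cap\mathcal O_2$, the active line contains a pair.*

*Proof.* The directions of $q_\perp$ at nonfree points form a set of measure at most $L^{O(1)}T^{-1/2}$. Suppose that the component $Y_0$ of $k^1$, for $R=TL^{-101}$, has no free point. By connectedness, $|q\times\hat q^1|\le T^{2/3}$ on $Y_0$. Lemma 5.1(a) with $\Psi=T^{-4/3}|q\times\hat q^1|^2$ then gives both $|v\times\hat q|=o(1)$ and $|v\times\hat q|\gtrsim1$. This proves the first claim.

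Now suppose that the active line at a free point has no pair. It has at most two resonant sites. By (5.6), all other sites within distance $\ell$ of them have $|h|>L$. By (5.7) and Lemma 3.1(a), there are exactly two, and their distance exceeds $L$. These are the only consequences of assumption 1 used in Section 4, so that section applies.

Follow $k(z)$ outward along the almost radial arc on which the direction of $q_\perp$ is constant. As long as $Y$ follows this arc, Lemma 5.2 applies, there is exactly one active line, and by continuity that line does not change. By (5.7), these points are good with a uniform margin. The continuation therefore reaches distance $3$, contrary to Proposition 4.1. ∎

### 5.4. A model curve

Take a free point of $Y\cap\mathcal O_1$ and translate its pair to contain $0$. By (5.7), Lemma 3.2 applies. It gives $k_3^0$ and two close eigenvalues of $\mathsf h(k_3^0)$. Let $\mu$ be one of them.

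Put $z=k_1+ik_2$, oriented so that its value $z^\circ$ at this point has modulus $\asymp T$. Use the coordinates $(z,E,k_3)$, and let $k^0(z)$ be the curve $E=\mu$, $k_3=k_3^0$.

**Lemma 5.4.** *If $|z-z^\circ|\le TL^{-101}$ and $k^0(z)$ is free, then $Y$ has a point within $O(T^{-1.7})$ of $k^0(z)$.*

*Proof.* Work in the disc of twice this radius. Let $G$ be the set of $z$ where all lines except the axis have $d>2T^{-0.6}$. Over $G$ consider the tube
$$|E-\mu|\le T^{-1.7},\qquad|k_3-k_3^0|\le T^{-1.7}.$$
By (5.7) and Lemma 3.2, $Y$ avoids its lateral boundary. So the part of $Y$ in the tube projects properly to $G$, with finite fibers. The projection is open and closed, and hence covers the component of $z^\circ$.

Each eigenvalue on another line corresponds to a site $a$, and excludes a disc of radius $O(T^{-0.6}/|a_\perp|)$. The relevant sites have $|a_\perp|>L$ and $|a|^2\lesssim T|a_\perp|$. In any disc of bounded size, the excluded radii therefore add up to
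$$\lesssim T^{-0.6}\sum_{|h_a|\lesssim T}\min(1,T|a|^{-2})\lesssim T^{-0.1}.$$
Through every free point passes a radial segment of length $10$ contained in $G$. A chain of circles, as in Proposition 4.1, joins any two such segments within $G$. ∎

## 6. Crossing a third sheet

So far we have used only that $V$ is real and smooth. Now let $\rho$ run through the sequence of Lemma 1.2, and define $T$ by $\rho=TL^{-15}$.

Translate along the axis so that $k_3^0\ge0$ is nearest to $\sqrt{\max(\mu,0)}$. Put
$$b=-2k_3^0\hat\gamma,\qquad\omega_a=1/m(\operatorname{dist}(a,\{0,b\})).$$
Let $\xi_1,\xi_2$ be an orthonormal basis of the spectral subspace for the two eigenvalues, extended by zero off the axis.

For each fixed $K$, the sites of the axis with $|h_a|\le K$ lie at bounded distance from $\{0,b\}$. On the other sites we iterate the equation, taking $K$ large and using (1.2). This gives
$$|\xi_{i,a}|\lesssim\omega_a/(1+|h_a|).\tag{6.1}$$

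### 6.1. Choice of the crossing

**Lemma 6.1.** *Along a subsequence, there is a site $c$ with $c_3>0$, $|c|=\rho+O(1)$ and $|c_\perp|\asymp TL^{-30}$, such that:*

1. *$h_c(k^0(z_c))=0$ for some $z_c$ with $|z_c-z^\circ|\le\frac12TL^{-101}$;*
2. *$|(W\xi_1)_c|+|(W\xi_2)_c|\gtrsim1/m(\rho)$;*
3. *$c_\perp$ is $J$ times a primitive vector of the projected lattice, with $J\le L^5$;*
4. *at $k^0(z_c)$, every site with $a_\perp=\vartheta c_\perp$, $\vartheta\ne0,1$, has $|h_a|\ge L^{30}(1+|\vartheta|)$.*

*Proof.* **Step 1: the radius.** Define
$$g_{ij}(r)=\sum_{a\in\mathbb Z\gamma}\alpha_j(r-a_3)e^{ia\cdot x_j}\xi_{i,a}.$$
We claim that $|g_{ij}(r)|\gtrsim1/m(\rho)$ for some $i,j$ and some $r=\rho+O(1)$.

If $|b|\to\infty$, then (6.1) lets us choose the basis with $\xi_{1,a}=\delta_{a0}+o(\omega_a)$. Thus $r=\rho$ works, by Lemma 1.2.

Otherwise we may assume that $\gamma$, $\mu$ and the $\xi_i$ are fixed, and that $\mu$ is a double eigenvalue. The constant Wronskian of its eigenfunctions gives $\eta_1*\xi_1+\eta_2*\xi_2=\delta_0$, with $|\eta_{i,a}|\lesssim(1+|a|)^{-1}/m(|a|)$. Hence
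$$\alpha_j(\rho)=\sum_{i,a}\eta_{i,a}e^{ia\cdot x_j}g_{ij}(\rho-a_3).$$
The terms with $|a|>K$ contribute $O(1/(Km(\rho)))$. A large fixed $K$ proves the claim.

**Step 2: the direction.** By (3.6), $z_c=-|c|^2(c_1-ic_2)^{-1}(1+O(L/\rho))$. So property 1 holds, with room to spare, near a cap of angular radius $L^{-O(1)}$ on the sphere of radius $r$.

Choose a real vector $c^*$ in this cap satisfying two conditions:

- it makes an angle at least $L^{-O(1)}$ with each nonzero vector $g+x_j-x_{j'}$, $g\in\Gamma$, of length at most $2L^2$;
- the number $|c^*|^2/|c^*_\perp|^2$ is at distance at least $L^{-O(1)}$ from all fractions with denominator at most $L^5$.

This is possible because only $L^{O(1)}$ points and circles have to be avoided.

**Step 3: properties 2 and 3.** Consider the slab
$$|c-c^*|\le T^{1/3},\qquad|\hat c^*\cdot(c-c^*)|\le1/L.$$
In it, $|c-a|=r-a_3+O(1/L)$ for sites of the axis with $|a|\le L^2$. By (1.1), (6.1) and Lemma 1.2,
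$$(W\xi_i)_c=\sum_jg_{ij}(r)e^{-ic\cdot x_j}+o(1/m(\rho)).$$

Apply Poisson summation with a smooth nonnegative cutoff adapted to the slab. By the first condition of Step 2, the characters $e^{-ic\cdot x_j}$ are asymptotically orthogonal. So property 2 holds for $\gtrsim T^{2/3}/L$ sites.

Write $c_\perp$ in a reduced basis of the projected lattice, and apply the divisor bound to its first coordinate. This shows that property 3 fails for at most $T^{o(1)}(L^{-4}T^{2/3}+LT^{1/3})$ sites. A set $\mathcal G$ of $\gtrsim T^{2/3}/L$ sites remains.

**Step 4: property 4.** For $a_\perp=\vartheta c_\perp$, formula (3.6) gives
$$h_a=s_a^2-Q_\vartheta(c)+\vartheta h_c-(1-\vartheta)E,\qquad Q_\vartheta(c)=\vartheta s_c^2+\vartheta(1-\vartheta)|c_\perp|^2.\tag{6.2}$$
Here $\vartheta\in J^{-1}\mathbb Z$ and $s_a-\vartheta s_c\in\frac{|\gamma|}{2J}\mathbb Z$. By Step 2, $|Q_\vartheta|\ge(1+|\vartheta|)T^2L^{-O(1)}$.

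So property 4 can fail only if $Q_\vartheta>0$, which forces $0<\vartheta\lesssim L^{30}$, and
$$\operatorname{dist}\Bigl(\pm\sqrt{Q_\vartheta(c)}-\vartheta s_c,\ \tfrac{|\gamma|}{2J}\mathbb Z\Bigr)\le L^{O(1)}/T.\tag{6.3}$$
There are $L^{O(1)}$ choices of $J$, $\vartheta$ and the sign.

Minkowski's theorem gives $e\in\Lambda\setminus\{0\}$ with $|e|\lesssim T^{1/10}$ and $|e\cdot\hat c^*|\le T^{-1/5}$. By double counting, some progression $c+ne$, $1\le n\le T^{1/10}$, contains $\gtrsim T^{1/10}/L$ points of $\mathcal G$.

Put $y(n)=\sqrt{Q_\vartheta(c+ne)}$. The form $Q_\vartheta$ is positive definite or has signature $(+,-,-)$. It is therefore definite on the $Q_\vartheta$-orthogonal complement of $(c_\perp,s_c)$. Since $e$ is almost perpendicular to that vector, $|y''|$ lies between $L^{-O(1)}|e|^2/T$ and $L^{O(1)}|e|^2/T$.

Suppose that (6.3) holds at $n_1<n_2<n_3$ with the same choices. Taking the second divided difference, we find that
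$$\tfrac12(n_2-n_1)(n_3-n_2)(n_3-n_1)\,y''(n_*)$$
lies within $(n_3-n_1)L^{O(1)}/T$ of $\frac{|\gamma|}{2J}\mathbb Z$, for some intermediate $n_*$. This number is at most $L^{O(1)}T^{-1/2}$, so the nearby lattice point is $0$. Hence $(n_2-n_1)(n_3-n_2)\le L^{O(1)}$.

Thus only $L^{O(1)}$ points of the progression satisfy (6.3), and some point of $\mathcal G$ has property 4. ∎

### 6.2. Proof of Theorem 2.2

Near $k^0(z_c)$ use the coordinates
$$\zeta_1=\mu-E,\qquad\zeta_2=h_c,\qquad\zeta_3=T^{3/2}(k_3-k_3^0),\qquad|\zeta_j|\le2L^{-2}.$$
In this polydisc $|q\cdot c_\perp|\lesssim L^{-2}$.

If $a_\perp$ is not parallel to $c_\perp$, then $|a_\perp\times c_\perp|\gtrsim1/L$. For $|a_\perp|\le10T$ this gives $|q\cdot a_\perp|\gtrsim L^{29}$. Together with Lemma 6.1 and (6.2), we obtain two facts.

- A point of the polydisc with $|q\cdot c_\perp|\ge L^{-4}/3$ is free.
- Off the axis, $|h_a|\ge L^{20}$ except on a set $\mathcal D$. This set consists of $c$ and at most one more site $c'$ of the same line, with $|s_{c'}+s_c|\le1$.

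In particular, $\omega_a\lesssim1/m(\rho)$ on $\mathcal D$.

**The reduced matrix.** The block of $H$ complementary to $\operatorname{span}(\xi_1,\xi_2)\oplus\ell_2(\mathcal D)$ has a bounded inverse. On vectors supported off the axis, this inverse is $O(L^{-20})$. The Schur complement is therefore
$$\begin{pmatrix}M_0&B'\\B&M_1\end{pmatrix},\qquad M_0=\zeta_1I+O(L^{-20}),\qquad M_1=\operatorname{diag}_{\mathcal D}(h_a)+O(L^{-20}).$$

Here $B_{ai}=(W\phi_i)_a$, where $\phi_i=\xi_i+O(L^{-20})$ in $\ell_2$. The vector $\phi_i$ vanishes on $\mathcal D$ and satisfies $H\phi_i=\sum_j(M_0)_{ji}\xi_j$ outside $\mathcal D$.

The argument for (6.1) applies to $\phi_i$. Using that bound where $|h_a|$ is large, and the $\ell_2$ bound elsewhere, we get $|\phi_{i,a}-\xi_{i,a}|=o(\omega_a)$ uniformly in $a$. The transposed problem is treated in the same way. Since $W$ is Hermitian,
$$B_{ai}=(W\xi_i)_a+o(1/m(\rho)),\qquad B'_{ia}=\overline{(W\xi_i)_a}+o(1/m(\rho)).\tag{6.4}$$
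All these entries are $O(1/m(\rho))$.

**A holomorphic function.** Put $F=\partial_{\zeta_1}\det M_0$, and consider the compact set
$$\mathcal K=\{k\in Y:\ |\zeta_j|\le L^{-2},\ |q\cdot c_\perp|\le L^{-3}\}.$$
On it, $|F|\le1$.

Take a point of $\mathcal K$ with $y:=|q\cdot c_\perp|\ge L^{-4}/3$. It is free. The line of $c$ has no pair, so by Lemma 5.3 the active line is the axis. Lemma 3.2 gives $\|M_0\|\lesssim L^{-20}$. It also gives $\operatorname{Im}h_a=2q\cdot c_\perp+O(T^{-0.7})$ on $\mathcal D$.

Set $N=B'M_1^{-1}B$. The $h_a$, $a\in\mathcal D$, do not depend on $\zeta_1$. By Cauchy's estimate,
$$\|N\|+L^{-2}\|\partial_{\zeta_1}N\|\lesssim\frac1{y\,m(\rho)^2},\qquad\partial_{\zeta_1}M_0=I+O(L^{-18}).$$
Since the point lies in $S$, we have $\partial_{\zeta_1}\det(M_0-N)=0$. Expanding this equation and using (6.4), we obtain
$$F=\sum_{a\in\mathcal D}\frac{|(W\xi_1)_a|^2+|(W\xi_2)_a|^2}{h_a}+o\Bigl(\frac1{y\,m(\rho)^2}\Bigr).\tag{6.5}$$
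In particular,
$$|F|\lesssim L^3m(\rho)^{-2}\qquad\text{on }\mathcal K\cap\{y=L^{-3}\}.\tag{6.6}$$

By Lemma 5.4, $\mathcal K$ contains a point $k^*$ with $\zeta_2=iL^{-4}+O(T^{-0.7})$ and $\zeta_1,\zeta_3=O(T^{-0.2})$. The terms of the sum in (6.5) have imaginary parts of the same sign. Property 2 of Lemma 6.1 thus gives
$$|F(k^*)|\gtrsim L^4m(\rho)^{-2}.\tag{6.7}$$

**The contradiction.** At each point of $\mathcal K$, either the axis or the line of $c$ is active. With Lemma 5.2, this gives $|\operatorname{Im}\zeta_j|\le3L^{-3}$ for all $j$. Consider the plurisubharmonic function
$$\Phi=\ln|F|-\sum_{j=1}^3\operatorname{Re}\cosh(L^3\zeta_j/3).$$
The subtracted terms are positive on $\mathcal K$ and bounded at $k^*$. In particular, $\Phi(k^*)\ge-O(T)$.

Where some $|\zeta_j|=L^{-2}$, we have $\Phi\le-e^{L/4}$. Where $y=L^{-3}$, we have $\Phi<\Phi(k^*)$ by (6.6) and (6.7). So $\Phi$ is smaller than $\Phi(k^*)$ on the whole boundary of $\mathcal K$ in $Y$.

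This contradicts the maximum principle on an analytic set without isolated points. Hence $Y=\varnothing$. ∎

## 7. Main results of the paper

**Theorem 7.1.** *Let $V$ satisfy Condition 1.1, and let $\lambda_0$ be an edge of a gap in the spectrum of $\mathcal A$. Then the set*
$$\{k\in\mathbb R^3/\Lambda:\ \lambda_0\in\operatorname{spec}\mathcal A(k)\}$$
*is finite.*

*Proof.* The set is compact. By Lemma 2.1 and Theorem 2.2, it is discrete. ∎

**Remark 7.2.** The theorem also holds for $\mathcal A=-\operatorname{div}g\nabla+V$, where the smooth real functions $g>0$ and $V$ are constant outside a periodic array of disjoint balls, finitely many per cell, and radial in each ball. Indeed,
$$\mathcal A-\lambda_0=g^{1/2}(-\Delta+\widetilde V)g^{1/2},\qquad\widetilde V=g^{-1/2}\Delta g^{1/2}+(V-\lambda_0)/g,$$
and Lemma 2.1 is unaffected by the outer factors. If $\widetilde V$ is nonconstant, it satisfies Condition 1.1. If it is constant, the relation $P\,\nabla H\,P=0$ forces $k\in\Lambda$. Theorem 7.3 holds for these operators with the same proof.

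Let $\lambda_0$ be the right edge of a gap. For a left edge, change the sign of $\mathcal A-\lambda_0$. Let $k^1,\dots,k^n$ be the points of Theorem 7.1. Let $\varsigma_{jl}$, $1\le l\le n_j$, be a basis of $\operatorname{Ker}(\mathcal A(k^j)-\lambda_0)$, orthonormal for the mean over $\Omega$. Put
$$\mathcal B_\varepsilon=\mathcal A_\varepsilon-\varepsilon^{-2}\lambda_0,\qquad(\Psi_j^\varepsilon f)(x)=e^{ik^j\cdot x/\varepsilon}\sum_l\varsigma_{jl}(x/\varepsilon)f_l(x).$$
Let $\chi$ be the indicator function of a sufficiently small ball about $0$.

**Theorem 7.3.** *Under Condition 1.1, there are an integer $N\ge2$ and nonnegative Hermitian $n_j\times n_j$ matrix polynomials $p_j$ with the following properties. Put $\mathcal B_{j,\varepsilon}=\varepsilon^{-2}p_j(-i\varepsilon\nabla)$. For small $\varepsilon>0$,*
$$\Bigl\|(\mathcal B_\varepsilon+I)^{-1}-\sum_j\Psi_j^\varepsilon(\mathcal B_{j,\varepsilon}+I)^{-1}(\Psi_j^\varepsilon)^*\Bigr\|_{L_2\to L_2}\le C\varepsilon^{2/N}.$$
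*Let $u$ be any function in the spectral subspace of $\mathcal B_\varepsilon$ for $[0,1]$, and put $f_j=\chi(-i\varepsilon\nabla)(\Psi_j^\varepsilon)^*u$. Then, for all $\tau\in\mathbb R$,*
$$\Bigl\|e^{-i\tau\mathcal B_\varepsilon}u-\sum_j\Psi_j^\varepsilon e^{-i\tau\mathcal B_{j,\varepsilon}}f_j\Bigr\|_{L_2}\le C(1+|\tau|)\,\varepsilon^{2/N}\|u\|_{L_2}.$$

*Proof.* For small real $\xi$, choose real-analytic isometries $U_j(\xi)$ from $\mathbb C^{n_j}$ onto the spectral subspace of $\mathcal A(k^j+\xi)$ near $\lambda_0$, with $U_j(0)$ given by the basis $\varsigma_{jl}$. The matrix
$$\mathfrak m_j(\xi)=U_j(\xi)^*\bigl(\mathcal A(k^j+\xi)-\lambda_0\bigr)U_j(\xi)$$
is nonnegative. By Theorem 7.1, it is invertible for $\xi\ne0$. Łojasiewicz's inequality for its determinant gives $\mathfrak m_j(\xi)\gtrsim|\xi|^N$, with one $N\ge2$ for all $j$.

Let $p_j$ be the Taylor polynomial of $\mathfrak m_j$ of degree $N$, plus a large multiple of $|\xi|^{2N}I$. Then $p_j(\xi)\gtrsim|\xi|^N$ everywhere, and $p_j-\mathfrak m_j=O(|\xi|^{N+1})$ near $0$.

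After scaling, we must approximate $\varepsilon^2(\mathcal A-\lambda_0+\varepsilon^2)^{-1}$. Outside the chosen spectral subspaces this operator is $O(\varepsilon^2)$. So is the contribution of $1-\chi$ to the approximating sum, since the $\varsigma_{jl}$ are bounded.

On the fiber $k^j+\xi$, the operator $\Psi_j^1\chi(-i\nabla)$ acts as $U_j(0)=U_j(\xi)+O(|\xi|)$. The remaining difference is therefore
$$\lesssim\frac{\varepsilon^2|\xi|}{|\xi|^N+\varepsilon^2}+\frac{\varepsilon^2|\xi|^{N+1}}{(|\xi|^N+\varepsilon^2)^2}\lesssim\varepsilon^{2/N}.$$

The function $u$ involves only fibers with $|\xi|\lesssim\varepsilon^{2/N}$. On them, Duhamel's formula bounds the error by $C(|\xi|+|\tau|\varepsilon^{-2}|\xi|^{N+1})$. This gives the second estimate. ∎
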